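\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{A logarithmic bound for complete subvarieties of strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete subvariety of a projectivized stratum of abelian differentials in genus~$g$ has dimension at most $\log_2 g$. The upper bounds in the literature are linear in~$g$. For $k$-differentials we obtain the bound $(1+o(1))\log_2 g$, uniformly in~$k$ and in the signature. Both results hold in every characteristic.

The proof evaluates the top self-intersection of a nef class on the fibre square of the universal curve. The diagonal contributes a negative term to this number, and over a stratum this term outweighs the rest once the dimension passes the stated bounds.
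\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $g\geq 2$ and $k\geq 1$, and let $\mu=(m_1,\dots,m_n)$ be a tuple of integers with sum $k(2g-2)$. The projectivized stratum of $k$-differentials of signature~$\mu$ is the closed subset
\[
\cP^k_g(\mu)=\Bigl\{(C,z_1,\dots,z_n)\,:\,\omega_C^{\otimes k}\cong\cO_C\Bigl(\sum_{i=1}^n m_iz_i\Bigr)\Bigr\}\subset M_{g,n}.
\]
As for the moduli space of curves, a basic measure of how far a stratum is from being affine is the largest dimension of a complete subvariety. See \cite{Che19a} and \cite[Section~6.2]{CY26} for this problem and its context. Strata with a pole of order at least~$k$ are affine \cite[Theorem~1.2]{Che22}, and unprojectivized strata of holomorphic abelian differentials contain no complete curves \cite{Gen20}. The open case is that of projectivized strata of finite area, above all for $k=1$.

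Three methods have been applied to this case, all over the complex numbers. First, exhaustion functions from flat geometry bound the Dolbeault cohomological dimension of a holomorphic abelian stratum, and hence the dimension of its complete subvarieties, by~$g$ \cite[Theorem~C]{Mon17}. This is close to the bound $g-2$ that these strata inherit from Diaz's theorem on~$M_g$ \cite{Dia84}. Second, the tautological ring of such a stratum is generated by an ample class~$\eta$ \cite{Che19b}, so the vanishing of a power of~$\eta$ bounds the dimension. Chen and Larson conjecture that $\eta^{\lfloor g/3\rfloor+1}=0$ and verify this for $g\leq 30$. They also show that $\eta^{\lfloor g/3\rfloor}\neq 0$ if there are enough simple zeros \cite{CL26}, so this method cannot give less than $\lfloor g/3\rfloor$ in general. Third, Mullane \cite{Mul26} uses the semipositivity of the Hodge bundle to exclude complete curves for $g\leq 5$ and for seven signatures in genus six. His criterion is never met for $g\geq 7$.

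\medskip
\paragraph{\textbf{The logarithmic bound}}
We work over an algebraically closed field of arbitrary characteristic. Our main result replaces the linear bounds by a logarithmic one.

\begin{theorem}\label{thm:abelian}
Every complete subvariety of a projectivized stratum $\cP^1_g(\mu)$ of abelian differentials has dimension at most $\log_2 g$.
\end{theorem}

For the principal strata in genus $g\geq 12$, the tautological ring is therefore non-zero in degrees that no complete subvariety reaches. Keel and Sadun \cite{KS03} found a gap of this kind for the moduli space of complex abelian varieties. For comparison, the known constructions of complete subvarieties of the whole of~$M_g$ also give dimensions of order $\log g$, see \cite{Cho23} and the references there.

For higher order differentials the leading term of the bound is the same, however large~$k$ and the number of singularities may be.

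\begin{theorem}\label{thm:general}
Let $k$ and $\mu$ be arbitrary. If $\cP^k_g(\mu)$ contains a complete subvariety of dimension $d\geq 1$, then
\begin{equation}\label{eq:general}
\Bigl(\frac{2g}{g+1}\Bigr)^{d+1}<\frac{g\,(d+1)^2}{2}.
\end{equation}
In particular $d\leq\log_2 g+2\log_2\log_2 g+O(1)$, with an absolute implied constant.
\end{theorem}

This uniformity has a consequence for arbitrary complete subvarieties of $M_{g,n}$. Beyond logarithmic dimension, their marked points and the canonical class are generically independent in the Picard group, see Corollary~\ref{cor:independent}.

Both theorems are upper bounds only. We do not decide whether some stratum contains a complete curve, and so we do not determine the exact maximal dimension.

\medskip
\paragraph{\textbf{The contribution of the diagonal}}
The two theorems follow from an inequality that holds for every complete family of smooth curves $\pi\colon X\to B$. Write $\kappa_m=\pi_*\bigl(c_1(\omega_\pi)^{m+1}\bigr)$, so that $\kappa_0=2g-2$.

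\begin{theorem}\label{thm:kappa}
Let $\pi\colon X\to B$ be a family of smooth curves of genus $g\geq 2$ over a smooth projective variety of dimension~$d$, and let $H$ be a nef divisor class on~$B$. Then for $0\leq j\leq d$
\[
\Bigl(\Bigl(\frac{4g}{g+1}\Bigr)^{j+2}-2^{j+2}\Bigr)\int_B\kappa_j\,H^{d-j}
\;\leq\;\sum_{l=0}^{j}\binom{j+2}{l+1}\int_B\kappa_l\,\kappa_{j-l}\,H^{d-j}.
\]
\end{theorem}

The difference of the two sides is an intersection number of nef classes on $X\times_BX$. The right hand side is what the two factors would give independently, and the left hand side is the correction supported on the diagonal. Over a holomorphic abelian stratum, $\kappa_m$ is $\eta^m$ times a number between $2g-2$ and $4g-4$, for every~$m$. The two sides then have size roughly $4^jg$ and $2^jg^2$, which forces $2^j$ to be at most of order~$g$.

The nef class we use comes from the N\'eron--Tate height of the sum of two points of a curve. Its positivity is the geometric form of the inequality behind Mumford's gap principle \cite{Mum65}. Over one-dimensional and arithmetic bases, self-intersections of such classes were studied by Zhang \cite{Zha10} and R.~de Jong \cite{dJ18}. The proportionality of the tautological classes on a stratum is due to Chen \cite{Che19b}. The new step is to combine these two facts in high degree.

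\medskip
\paragraph{\textbf{An example: The principal stratum in genus $15$}}
Let $k=1$ and $\mu=(1^{28})$. Over the complex numbers $\eta^5\neq0$ by \cite[Theorem~1.1]{CL26}, so tautological relations do not exclude a complete fivefold. On this stratum $\kappa_m=\nu_m\eta^m$ with the following coefficients.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$m$ & 0 & 1 & 2 & 3 & 4\\ \hline
$\nu_m$ & 28 & 42 & 49 & 105/2 & 217/4\\ \hline
\end{tabular}
\end{center}
On a complete fourfold, Theorem~\ref{thm:kappa} with $j=4$ would give
\[
147392<\bigl((15/4)^6-2^6\bigr)\,\nu_4\;\leq\;12\,\nu_0\nu_4+30\,\nu_1\nu_3+20\,\nu_2^2=132398.
\]
Hence complete subvarieties of this stratum have dimension at most three.

\section{Tautological classes on complete families}\label{sec:taut}

Varieties are irreducible and Chow groups have rational coefficients. We write $\equiv$ for numerical equivalence. We use throughout that intersection numbers of nef divisor classes on a projective variety are non-negative \cite{Kle66}. We abbreviate
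\[
G=2g-2,\qquad a_i=1+\frac{m_i}{k},\qquad\text{so that}\qquad\sum_{i=1}^n(a_i-1)=G.
\]

\subsection{Positivity}\label{sec:positivity}

Let $\pi\colon X\to B$ be a family of smooth curves of genus~$g$ over a smooth projective variety, and let $K=c_1(\omega_\pi)$. The class $\kappa_1=12\lambda_1$ is ample on~$M_g$ in every characteristic \cite[Section~5]{Mum77}. Consequently $\kappa_1$ is nef on~$B$.

Suppose that $T\to B$ is a morphism from a smooth projective curve. Then $Y=X\times_BT$ is a smooth projective surface, and we keep the letter~$K$ for its relative canonical class. We have $K^2=\deg_T\kappa_1\geq0$, and a section~$x$ of $Y\to T$ satisfies $x^2=-K\cdot x$ by adjunction. A fibre~$F$ is numerically non-trivial and has square zero. The Hodge index theorem thus gives
\begin{equation}\label{eq:hodge}
D^2\leq0\qquad\text{for every divisor $D$ on $Y$ with $D\cdot F=0$.}
\end{equation}
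We recall a standard consequence.

\begin{lemma}\label{le:Knef}
The classes $G(G+2)K-\pi^*\kappa_1$ and $K$ are nef on~$X$.
\end{lemma}

\begin{proof}
A morphism $T\to X$ defines a morphism $T\to B$ and a section~$x$ of $Y\to T$. Applying~\eqref{eq:hodge} to $D=Gx-K$ yields $G(G+2)\,K\cdot x\geq K^2\geq0$.
\end{proof}

Now let $Z\subset M_{g,n}$ be a complete subvariety of dimension~$d$. Choose a component dominating~$Z$ of its preimage in the fine moduli space with full level structure, for a level at least three and prime to the characteristic. Then take a smooth projective alteration \cite{dJ96}. This gives a smooth projective variety~$B$ of dimension~$d$ with a generically finite surjection $B\to Z$, induced by a family $\pi\colon X\to B$ with disjoint sections $S_1,\dots,S_n$. We call this a \emph{family associated with~$Z$}.

The classes $\psi_i=K|_{S_i}=-S_i|_{S_i}$ on~$B$ are nef by Lemma~\ref{le:Knef}. Moreover, $M_{g,n}$ is open in the $n$-fold fibre power of the universal curve, where $\sum\psi_i$ is relatively ample over~$M_g$. Hence $\sum\psi_i+c\,\kappa_1$ is ample on $M_{g,n}$ for large~$c$, and
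\begin{equation}\label{eq:big}
\int_B\Bigl(\sum_{i=1}^n\psi_i+c\,\kappa_1\Bigr)^d>0.
\end{equation}
Note that our $\kappa$-classes are those of the unpointed curves.

\subsection{The $\kappa$-classes of a stratum}

If all $a_i$ are positive, we define for real $m\geq0$
\begin{equation}\label{eq:nu}
\nu_m=\sum_{i=1}^n\bigl(a_i-a_i^{-m}\bigr).
\end{equation}
In particular $\nu_0=G$. The relations in the next proposition are those of \cite[Proposition~2.1]{Che19b}, with $\eta$ divided by~$k$. We include the proof to fix the normalization and to cover all characteristics.

\begin{prop}\label{prop:classes}
Let $Z\subset\cP^k_g(\mu)$ be a complete subvariety of dimension $d\geq1$, with associated family $X\to B$. Then all $a_i$ are positive, and there is a nef class~$\eta$ on~$B$ with $\int_B\eta^d>0$ and
\[
\kappa_m=\nu_m\,\eta^m\qquad\text{for all integers $m\geq0$.}
\]
Moreover $\nu_m\geq0$ for $m=0,1,\dots,d$.
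\end{prop}

\begin{proof}
The line bundle $\omega_\pi^{\otimes k}(-\sum m_iS_i)$ is trivial on every fibre. By the seesaw theorem it is a pullback from~$B$. So there is a class~$\eta$ with
\[
K=\pi^*\eta+\sum_{i=1}^n(a_i-1)S_i.
\]
Since the sections are disjoint, restriction to~$S_i$ gives $\eta=a_i\psi_i$. Pushing forward the identity
\[
K^{m+1}-\pi^*\eta^{m+1}=(K-\pi^*\eta)\sum_{l=0}^mK^l\,\pi^*\eta^{m-l}
\]
we find
\begin{equation}\label{eq:kappapsi}
\kappa_m=\sum_{i=1}^n(a_i-1)\sum_{l=0}^m\psi_i^l\,\eta^{m-l}.
\end{equation}

As $G>0$, some $a_i$ exceeds one, and so $\eta$ is nef. Suppose that some other $a_i$ is non-positive. Then $-\eta$ is nef as well. Hence $\eta\equiv0$, and $\psi_i\equiv0$ whenever $a_i\neq0$. Equation~\eqref{eq:kappapsi} becomes $\kappa_1+\sum_{a_i=0}\psi_i\equiv0$. All these summands are nef, so each of them is numerically trivial. This contradicts~\eqref{eq:big}.

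Thus all $a_i$ are positive. Substituting $\psi_i=\eta/a_i$ into~\eqref{eq:kappapsi} and summing the geometric series gives $\kappa_m=\nu_m\eta^m$. The divisor class in~\eqref{eq:big} is now a multiple of~$\eta$. Therefore $\int_B\eta^d$ is non-zero, and it is positive since $\eta$ is nef. Finally, for $m\leq d$ we have
\[
\nu_m\int_B\eta^d=\int_XK^{m+1}\,\pi^*\eta^{d-m}\geq0
\]
by Lemma~\ref{le:Knef}.
\end{proof}

\section{A nef class on the fibre square}\label{sec:square}

In this section we prove Theorem~\ref{thm:kappa}. No differentials or marked points are involved. Let $\pi\colon X\to B$ be as in that theorem, and let $q\colon X\times_BX\to B$ be the projection. Denote by $K_1,K_2$ the pullbacks of~$K$ from the two factors and by $\Delta$ the diagonal. We set
\begin{equation}\label{eq:L}
L=K_1+K_2-\varepsilon\Delta,\qquad\text{where}\quad\varepsilon=\frac{2g-2}{g+1}=\frac{2G}{G+4}.
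\end{equation}
Note that $2+\varepsilon=4g/(g+1)$.

\begin{prop}\label{prop:nef}
The class $L$ is nef on $X\times_BX$.
\end{prop}

\begin{proof}
Let $T\to X\times_BX$ be a morphism from a smooth projective curve. It defines a surface $Y\to T$ as in Section~\ref{sec:positivity}, together with two sections $x$ and~$y$. The degrees of $K_1$, $K_2$ and $\Delta$ on~$T$ are $K\cdot x$, $K\cdot y$ and $x\cdot y$ respectively. This includes the case $x=y$, because $\Delta|_\Delta=-K$.

The divisor $D=G(x+y)-2K$ has degree zero on the fibres. By~\eqref{eq:hodge} and adjunction,
\[
0\geq D^2=G^2\bigl(2\,x\cdot y-K\cdot(x+y)\bigr)-4G\,K\cdot(x+y)+4K^2.
\]
Rearranging, we obtain
\[
G(G+4)\deg_TL=G(G+4)\,K\cdot(x+y)-2G^2\,x\cdot y\;\geq\;4K^2\;\geq\;0.\qedhere
\]
\end{proof}

Next we separate the contribution of the diagonal to the powers of~$L$.

\begin{prop}\label{prop:push}
For every integer $j\geq0$,
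\[
q_*\bigl(L^{j+2}\bigr)=\sum_{l=0}^j\binom{j+2}{l+1}\kappa_l\,\kappa_{j-l}-\bigl((2+\varepsilon)^{j+2}-2^{j+2}\bigr)\,\kappa_j.
\]
\end{prop}

\begin{proof}
Let $A=K_1+K_2$. Flat base change and the projection formula give $q_*(K_1^aK_2^b)=\kappa_{a-1}\kappa_{b-1}$, with the convention $\kappa_{-1}=0$. Hence $q_*(A^{j+2})$ is the sum over~$l$ in the statement. It remains to push forward
\[
L^{j+2}-A^{j+2}=-\varepsilon\,\Delta\cdot\sum_{i=0}^{j+1}L^iA^{j+1-i}.
\]
Under the identification $\Delta\cong X$, the class $A$ restricts to $2K$ and the class $L$ restricts to $(2+\varepsilon)K$. The pushforward therefore equals
\[
-\varepsilon\sum_{i=0}^{j+1}(2+\varepsilon)^i\,2^{j+1-i}\;\pi_*\bigl(K^{j+1}\bigr)=-\bigl((2+\varepsilon)^{j+2}-2^{j+2}\bigr)\,\kappa_j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
The variety $X\times_BX$ has dimension $d+2$. By Proposition~\ref{prop:nef} the intersection number $L^{j+2}\cdot q^*H^{d-j}$ is non-negative. Proposition~\ref{prop:push} shows that this number is the right hand side of the claimed inequality minus its left hand side.
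\end{proof}

\section{The dimension bounds}\label{sec:bounds}

Let $Z\subset\cP^k_g(\mu)$ be a complete subvariety of dimension $d\geq1$. We apply Theorem~\ref{thm:kappa} to an associated family with $H=\eta$. By Proposition~\ref{prop:classes} we may divide by $\int_B\eta^d$, and we obtain
\begin{equation}\label{eq:master}
\Bigl(\Bigl(\frac{4g}{g+1}\Bigr)^{j+2}-2^{j+2}\Bigr)\,\nu_j\;\leq\;\sum_{l=0}^j\binom{j+2}{l+1}\nu_l\,\nu_{j-l}\qquad\text{for $0\leq j\leq d$.}
\end{equation}
These inequalities depend on~$Z$ only through its dimension. What remains is to estimate the numbers~$\nu_m$.

\subsection{Arbitrary signatures}

In the presence of poles $\nu_d$ may vanish, and then~\eqref{eq:master} says nothing for $j=d$. We therefore use the degree just below.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We need two properties of~\eqref{eq:nu}. First, the convexity of $a\mapsto a^{-m}$ on $a>0$ gives $a^{-m}\geq1-m(a-1)$, and hence
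\begin{equation}\label{eq:upper}
\nu_m\leq(m+1)\,G.
\end{equation}
Second, the function $m\mapsto\nu_m$ is concave, and $\nu_d\geq0$ by Proposition~\ref{prop:classes}. Hence
\begin{equation}\label{eq:concave}
\nu_l\leq(d-l)\,\nu_{d-1}\qquad\text{for $0\leq l\leq d-1$.}
\end{equation}
The case $l=0$ shows that $\nu_{d-1}>0$.

Let $j=d-1$. For an integer~$l$ with $j/2\leq l\leq j$, the numbers $\nu_l$ and $\nu_{j-l}$ are non-negative. So~\eqref{eq:upper} and~\eqref{eq:concave} give
\[
\nu_l\,\nu_{j-l}\leq(d-l)^2\,G\,\nu_j\leq\frac{(d+1)^2}{4}\,G\,\nu_j.
\]
By symmetry the last bound holds for all $0\leq l\leq j$. The binomial coefficients in~\eqref{eq:master} add up to less than $2^{j+2}$. Dividing by $2^{j+2}\nu_j$ we conclude that
\[
\Bigl(\frac{2g}{g+1}\Bigr)^{d+1}\leq1+\frac{(g-1)(d+1)^2}{2}<\frac{g\,(d+1)^2}{2},
\]
which is~\eqref{eq:general}.

Since $2g/(g+1)\geq4/3$, this inequality implies $d=O(\log g)$. Then $(1+1/g)^{d+1}$ is bounded by an absolute constant. Using~\eqref{eq:general} once more gives $2^d=O\bigl(g(\log g)^2\bigr)$, which is the second assertion.
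\end{proof}

\begin{cor}\label{cor:independent}
Let $Z\subset M_{g,n}$ be a complete subvariety whose dimension $d\geq1$ violates~\eqref{eq:general}. Let $(C,z_1,\dots,z_n)$ be the pointed curve over its geometric generic point. Then $\omega_C,\cO_C(z_1),\dots,\cO_C(z_n)$ are $\mathbb{Z}$-linearly independent in $\operatorname{Pic}(C)$.
\end{cor}

\begin{proof}
Suppose that $\omega_C^{\otimes k}\cong\cO_C(\sum m_iz_i)$ is a non-trivial relation. We may assume $k\geq0$. The relation is a closed condition, so it holds on all of~$Z$. If $k>0$, then $Z$ lies in a stratum, contrary to Theorem~\ref{thm:general}.

If $k=0$, then $\sum m_iS_i=\pi^*\beta$ on an associated family, for some class~$\beta$ on~$B$. Restriction to the sections gives $\beta=-m_i\psi_i$ for all~$i$. The $m_i$ add up to zero and are not all zero, so both signs occur. As the $\psi_i$ are nef, it follows that $\beta\equiv0$ and that $\psi_i\equiv0$ for some~$i$, say $i=1$. Lemma~\ref{le:Knef} restricted to~$S_1$ now shows that $\kappa_1\equiv0$. Since $\psi_1+c\,\kappa_1$ is ample on $M_{g,1}$ for large~$c$, the variety~$Z$ lies in a fibre of $M_{g,n}\to M_{g,1}$. These fibres are finite quotients of open subsets of a power of an affine curve. They contain no complete curve, a contradiction.
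\end{proof}

\subsection{Abelian differentials}

For $k=1$ the numbers $\nu_m$ are bounded independently of~$m$. This removes the term $\log_2\log_2g$, and some care in low degree removes the additive constant as well.

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Suppose that $d>\log_2g$, and let $j$ be the integer with
\[
2^{j-1}\leq g\leq2^j-1.
\]
Then $2\leq j\leq d$. By Proposition~\ref{prop:classes} all $m_i$ are non-negative, and $a_i\geq2$ whenever $m_i\neq0$. For integers $m\geq0$ we can write
\[
\nu_m=G\,(s_0+\dots+s_m),\qquad\text{where}\quad s_l=\frac1G\sum_{i=1}^nm_i\,a_i^{-l}.
\]
Here $s_0=1$ and $0<s_l\leq2^{-l}$. Consequently
\begin{equation}\label{eq:abeliannu}
G=\nu_0\leq\nu_1\leq\nu_2\leq\cdots\qquad\text{and}\qquad\nu_m\leq(2-2^{-m})\,G.
\end{equation}
Define
\[
\varphi_j(g)=\frac{1}{2g-2}\Bigl(\Bigl(\frac{4g}{g+1}\Bigr)^{j+2}-2^{j+2}\Bigr)=\frac{1}{g+1}\sum_{i=0}^{j+1}\Bigl(\frac{4g}{g+1}\Bigr)^i\,2^{j+1-i}.
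\]
With this notation~\eqref{eq:master} reads
\begin{equation}\label{eq:phi}
\varphi_j(g)\leq\sum_{l=0}^j\binom{j+2}{l+1}\frac{\nu_l\,\nu_{j-l}}{G\,\nu_j}.
\end{equation}
We show that this inequality fails.

\medskip
\paragraph{\textbf{Case 1: Suppose $j=2$}}
Then $g\in\{2,3\}$. The Cauchy--Schwarz inequality gives $s_2\geq s_1^2$. Together with $s_1\leq1/2$ this implies
\[
\frac{\nu_1^2}{G\,\nu_2}=\frac{(1+s_1)^2}{1+s_1+s_2}\leq1+\frac{s_1}{1+s_1+s_1^2}\leq\frac97.
\]
So the right hand side of~\eqref{eq:phi} is at most $8+6\cdot\frac97<16$. But $\varphi_2(2)=1400/81$ and $\varphi_2(3)=65/4$ both exceed~$16$.

\medskip
\paragraph{\textbf{Case 2: Suppose $j\geq3$}}
By~\eqref{eq:abeliannu} we have $\nu_l\nu_{j-l}/\nu_j\leq\nu_{\min(l,j-l)}$, and the right hand side of~\eqref{eq:phi} is at most
\[
R_j=\sum_{l=0}^j\binom{j+2}{l+1}\bigl(2-2^{-\min(l,\,j-l)}\bigr).
\]
The function $t\mapsto t^i/(t+1)^{i+1}$ is decreasing for $t\geq i$, so $\varphi_j(t)$ is decreasing for $t\geq j+1$. Since $g\geq2^{j-1}\geq j+1$, it suffices to prove $\varphi_j(2^j-1)>R_j$. For $j\leq6$ this is read off from the following table, in which the values of~$\varphi_j$ are rounded down.
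\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$j$ & 3 & 4 & 5 & 6\\ \hline
\rule{0pt}{11pt}$\varphi_j(2^j-1)$ & 41 & 97 & 216 & 463\\ \hline
$R_j$ & 40 & 92 & 199.5 & 427.25\\ \hline
\end{tabular}
\end{center}
For $j\geq7$ we put $r=j+2\geq9$. Bernoulli's inequality gives
\[
\varphi_j(2^j-1)=2^{r+1}\,\frac{2^r(1-2^{2-r})^r-1}{2^r-8}\geq2^{r+1}\Bigl(1-\frac{4r-7}{2^r-8}\Bigr).
\]
On the other hand, replacing $\min(l,j-l)$ by~$l$ can only increase~$R_j$, whence
\[
R_j\leq\sum_{i=0}^r\binom ri\bigl(2-2^{1-i}\bigr)=2^{r+1}\bigl(1-(3/4)^r\bigr).
\]
It remains to check that $4r-7<(3/2)^r-8\,(3/4)^r$. This holds because $8\,(3/4)^r<1$ and $(3/2)^r>4r-6$ for all $r\geq9$.
\end{proof}

\section{Examples and outlook}\label{sec:outlook}

We close with a class of signatures for which the additive constant improves, and with the limits of the inequalities~\eqref{eq:master}.

\medskip
\paragraph{\textbf{Strata with few zeros}}
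Let $k$ be arbitrary and suppose that all $m_i$ are non-negative. Then $\nu_m$ is positive and increasing in~$m$, and it is less than $\sum a_i=2g-2+n$. Taking $j=d$ in~\eqref{eq:master} and dividing by $2^{d+2}\nu_d$, we see that a complete subvariety of dimension $d\geq1$ requires
\[
\Bigl(\frac{2g}{g+1}\Bigr)^{d+2}<2g-1+n.
\]
For sequences of such strata with $n=o(g)$, for instance the minimal strata, this gives $d\leq\log_2g-1+o(1)$.

\medskip
\paragraph{\textbf{The remaining range}}
For holomorphic abelian differentials, Theorem~\ref{thm:abelian} is all that~\eqref{eq:master} can give, up to an additive constant. Indeed, put $r=j+2$. By~\eqref{eq:abeliannu} the left hand side of~\eqref{eq:master} is less than $2^{r+1}(2^r-1)\,G$, while the right hand side is at least $(2^r-2)\,G^2$. So the inequality holds whenever $g-1\geq6\cdot2^j$. A bound of smaller order than $\log g$ would need a further source of positivity. The same applies to the question whether complete curves exist in the holomorphic strata of genus $g\geq7$, which remains open.

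\begin{thebibliography}{Mum77}

\bibitem[Che19a]{Che19a}
D.~Chen, \emph{Affine geometry of strata of differentials}, J. Inst. Math. Jussieu \textbf{18} (2019), 1331--1340.

\bibitem[Che19b]{Che19b}
D.~Chen, \emph{Tautological ring of strata of differentials}, Manuscripta Math. \textbf{158} (2019), 345--351.

\bibitem[Che22]{Che22}
D.~Chen, \emph{Nonvarying, affine, and extremal geometry of strata of differentials}, arXiv:2209.05539.

\bibitem[CL26]{CL26}
D.~Chen and H.~Larson, \emph{Independence of tautological classes and cohomological stability for strata of differentials}, arXiv:2603.23850.

\bibitem[CY26]{CY26}
D.~Chen and F.~Yu, \emph{An algebro-geometric perspective on the topology of moduli spaces of differentials}, arXiv:2601.13127.

\bibitem[Cho23]{Cho23}
D.~Choi, \emph{Complete subvarieties of $M_{g,n}$ and a lifting problem}, arXiv:2304.08568.

\bibitem[Dia84]{Dia84}
S.~Diaz, \emph{A bound on the dimensions of complete subvarieties of $\mathcal{M}_g$}, Duke Math. J. \textbf{51} (1984), 405--408.

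\bibitem[Gen20]{Gen20}
Q.~Gendron, \emph{Les strates ne poss\`edent pas de vari\'et\'es compl\`etes}, C. R. Math. Acad. Sci. Paris \textbf{358} (2020), 197--200.

\bibitem[dJ96]{dJ96}
A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

\bibitem[dJ18]{dJ18}
R.~de Jong, \emph{N\'eron--Tate heights of cycles on Jacobians}, J. Algebraic Geom. \textbf{27} (2018), 339--381.

\bibitem[KS03]{KS03}
S.~Keel and L.~Sadun, \emph{Oort's conjecture for $A_g\otimes\mathbb{C}$}, J. Amer. Math. Soc. \textbf{16} (2003), 887--900.

\bibitem[Kle66]{Kle66}
S.~Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. (2) \textbf{84} (1966), 293--344.

\bibitem[Mon17]{Mon17}
G.~Mondello, \emph{On the cohomological dimension of the moduli space of Riemann surfaces}, Duke Math. J. \textbf{166} (2017), 1463--1515.

\bibitem[Mul26]{Mul26}
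S.~Mullane, \emph{Semipositivity and complete subvarieties of projectivised strata of holomorphic differentials}, arXiv:2610.41287.

\bibitem[Mum65]{Mum65}
D.~Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.

\bibitem[Mum77]{Mum77}
D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math. (2) \textbf{23} (1977), 39--110.

\bibitem[Zha10]{Zha10}
S.-W.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. \textbf{179} (2010), 1--73.

\end{thebibliography}

\end{document}
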